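\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\newcommand{\map}{\dashrightarrow}
\newcommand{\wt}{\widetilde}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gal}{\textup{Gal}}
\newcommand{\Div}{\textup{Div}}
\newcommand{\Pic}{\textup{Pic}}
\newcommand{\Res}{\textup{Res}}
\newcommand{\reg}{\textup{reg}}
\newcommand{\per}{\textup{per}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sO}{\mathscr{O}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Periodic covers of rational self-maps]{Periodic covers of rational self-maps and singular spaces with trivial canonical class}
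\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a dominant rational self-map of a complex variety. A finite cover is called periodic if it is birational to its own pull-back by an iterate of $f$. Assuming only that $f$ has a Zariski dense orbit, we prove that the Galois group of the tower of periodic covers is virtually nilpotent of class at most two. It is finite unless some periodic cover maps equivariantly onto a semiabelian variety. We deduce a parametrization of invariant finite correspondences in any dimension, of the kind obtained by Medvedev--Scanlon and Pakovich for maps of the line. The proof rests on the structure theory of klt varieties with trivial canonical class.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

One consequence of the Beauville--Bogomolov theorem is that a projective manifold with $c_1=0$ has few \'etale covers: up to a finite group, they all come from an abelian variety. Druel extended the decomposition to klt varieties of dimension at most five (\cite{druel}). Greb, Guenancia and Kebekus (\cite{ggk}) and H\"oring and Peternell (\cite{hp}) then removed the bound on the dimension. The corresponding statement about covers was obtained only recently, by Fu, Guo, Song and Wang.

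\begin{thm}[{\cite[Theorem 1.3]{fgsw}}]\label{thm:fgsw}
Let $Y$ be a complex projective klt variety with $K_Y\equiv 0$. There is a finite cover $A\times Y'\to Y$, \'etale in codimension one, where $A$ is an abelian variety and $Y'_\reg$ is simply connected. In particular, $\pi_1(Y_\reg)$ has a finitely generated abelian subgroup of finite index.
\end{thm}

The aim of this paper is to show that Theorem \ref{thm:fgsw} controls the finite covers of dynamical systems on \emph{all} varieties, whatever their Kodaira dimension.

A \emph{system} is a pair $(X,f)$, where $X$ is a complex variety and $f\colon X\map X$ is a dominant rational map. It is \emph{transitive} if every rational function invariant under $f$ is constant. By \cite{ac}, this holds if and only if $f$ has a Zariski dense orbit. A finite cover $Y\to X$, possibly ramified, is \emph{periodic} if it is birational over $X$ to its pull-back by some iterate of $f$. That iterate then lifts to $Y$. The periodic covers form a tower with a profinite Galois group, which we denote by $\Pi(f)$.

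Isogenies give an obvious supply of periodic covers. We call $(X,f)$ \emph{exceptional} if there are a periodic cover $Y$, a lift $g$ to $Y$ of an iterate of $f$, a semiabelian variety $G\neq 0$, a morphism $a\colon G\to G$ and a dominant rational map $\alpha\colon Y\map G$ such that $\alpha\circ g=a\circ\alpha$. Our main result says that infinite towers have no other source.

\begin{thm}\label{thm:main}
Let $(X,f)$ be a transitive system. Then the following holds.
\begin{enumerate}
\item The group $\Pi(f)$ is topologically finitely generated, and it has an open subgroup that is nilpotent of class at most two.
\item If $X$ is not uniruled, then $\Pi(f)$ has an open abelian subgroup.
\item The group $\Pi(f)$ is infinite if and only if $(X,f)$ is exceptional.
\end{enumerate}
\end{thm}

\begin{rem}
Nothing is assumed about the degree of $f$, its dynamical degrees or its indeterminacy locus. For instance, the theorem applies to Cremona transformations in any number of variables. Class two does occur (Example \ref{exmp:heisenberg}). Transitivity is needed, since $\Pi(\textup{id}_X)$ is the absolute Galois group of $\C(X)$. Part (1) may be viewed as a dynamical analogue of Campana's abelianity conjecture (\cite{campana}).
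\end{rem}

A transitive system that is not exceptional therefore has a \emph{maximal periodic cover} $\pi\colon\wt X\to X$. It is Galois with group $\Pi(f)$, and $f$ lifts to a map $\wt f\colon\wt X\map\wt X$. This cover parametrizes every invariant finite correspondence.

\begin{thm}\label{thm:correspondences}
Let $(X,f)$ be a transitive system that is not exceptional, and let $(X',f')$ be any system. Let $V\subseteq X\times X'$ be a subvariety that dominates both factors, is generically finite over $X$, and is invariant under an iterate of $f\times f'$. Then there exist integers $k\ge 0$ and $\ell\ge 1$, and a dominant rational map $h\colon\wt X\map X'$ with
$$h\circ\wt f^{\,\ell}=(f')^{\ell}\circ h,$$
such that $V$ is the closure of the image of $(f^k\circ\pi,\,h)$. If $f$ is birational, one can take $k=0$, so that the degree of $V$ over $X$ is at most the order of $\Pi(f)$.
\end{thm}

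\begin{cor}\label{cor:commensurable}
Let $(X,f)$ and $(X',f')$ be transitive systems that are not exceptional, with $f$ and $f'$ birational. An iterate of $f\times f'$ preserves a subvariety that is dominant and generically finite over both factors if and only if $\wt f^{\,\ell}$ and $\wt{f'}{}^{\ell}$ are birationally conjugate for some $\ell\ge 1$.
\end{cor}

In the same way, the algebraic solutions of linear difference equations and the invariant webs of $f$ all become single-valued on $\wt X$ (Corollary \ref{cor:difference}).

\medskip

The closest earlier work concerns $X=\mathbb{P}^1$. The exceptional maps of degree at least two are then the power, Chebyshev and Latt\`es maps. Medvedev and Scanlon classified invariant curves for the remaining polynomials (\cite{ms}). Pakovich treated rational functions (\cite{pak_lattes,pak_curves}), and in that case $\wt X$ is the universal cover of his maximal orbifold. These proofs rely on Ritt's theory and on the Euler characteristic of orbifold curves. In higher dimension, Nakayama and Zhang studied \'etale endomorphisms by means of the Iitaka, Albanese and rationally connected fibrations (\cite{nz}), and we follow their general plan. The field of periodic covers is a variant of the \emph{core} of difference algebra, which goes back to Babbitt (\cite{babbitt}). The reason for looking at correspondences between two factors is the trichotomy of Chatzidakis and Hrushovski (\cite{ch99,ch08}); see Remark \ref{rem:trichotomy}.

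The proof of Theorem \ref{thm:main} uses the maximal rationally connected fibration of a sufficiently large periodic cover. On its base, the branch divisors of all periodic covers can be contracted simultaneously. This yields a variety with trivial canonical class to which Theorem \ref{thm:fgsw} applies. That variety is singular in general, even if one starts with an automorphism of a K3 surface, so the smooth decomposition theorem would not be enough. Along the fibers, we use the uniform Jordan property of rationally connected varieties. Jordan constants were used to control fundamental groups in \cite{bfms}.

\begin{rem}[Scope]
This paper applies the decomposition theorem and does not improve on it. It leaves untouched the main open problems about the irreducible factors, such as their boundedness and the existence of rational curves. Theorem \ref{thm:correspondences} does not list the semiconjugacies $h$, as Ritt's theory does for polynomials. Finally, Theorems \ref{thm:fgsw} and \ref{thm:mmp} are quoted from preprints of 2026. They enter only through Section \ref{sec:nonuniruled}, and are not needed when all periodic covers of $X$ are rationally connected.
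\end{rem}

Section \ref{sec:notation} collects the results that we quote. In Section \ref{sec:covers}, we define $\Pi(f)$ and bound the branch locus of periodic covers. Section \ref{sec:nonuniruled} treats varieties that are not uniruled, and Section \ref{sec:semiabelian} produces semiabelian factors from abelian covers. Theorem \ref{thm:main} is proved in Section \ref{sec:main}, and Theorem \ref{thm:correspondences} in Section \ref{sec:correspondences}.

\section{Notation, conventions, and basic facts}\label{sec:notation}

\begin{say}[Global conventions]
Varieties and subvarieties are irreducible and reduced. They are defined over $\C$ unless another field is specified. Systems are taken up to birational conjugacy. Thus $(X,f)$ amounts to the field $K:=\C(X)$ together with the $\C$-endomorphism $\sigma:=f^*$.

We fix an algebraic closure $\bar K$. As $K$ is finite over $\sigma^k(K)$, the map $\sigma^k$ extends to an automorphism of $\bar K$. We call any such automorphism an \emph{extension of $\sigma^k$}. If $\tau$ is one of them, the others are the $\tau\circ\gamma$ with $\gamma\in\Gal(\bar K/K)$. The compositum of two subfields $L,M\subseteq\bar K$ is written $LM$.
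\end{say}

\begin{lemma}\label{lemma:transitive}
Let $(K,\sigma)$ be transitive, let $\tau$ be an extension of $\sigma^k$ with $k\ge1$, and let $L/K$ be a finite extension with $\tau(L)\subseteq L$. Then $(L,\tau)$ is transitive.
\end{lemma}

\begin{proof}
Let $u\in K$ be fixed by $\sigma^k$. The elementary symmetric functions of $u,\sigma(u),\dots,\sigma^{k-1}(u)$ are fixed by $\sigma$, hence constant, and so $u\in\C$. Let now $u\in L$ be fixed by $\tau$, with minimal polynomial $P$ over $K$. Applying $\sigma^k$ to the coefficients of $P$ gives a monic polynomial of the same degree that vanishes at $u$. Thus the coefficients of $P$ are fixed by $\sigma^k$, and $u\in\C$.
\end{proof}

\begin{say}[Kodaira dimension]\label{say:kodaira}
Let $f$ be a dominant rational self-map of a projective manifold $X$ with $\kappa(X)\ge1$. By \cite[Theorem A]{nz}, it induces an automorphism of finite order on the image of each pluricanonical map. Hence $\kappa(X)\le0$ whenever $(X,f)$ is transitive.
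\end{say}

\begin{say}[Minimal models]
Our reference for singularities is \cite{km}. The canonical class of a projective manifold that is not uniruled is pseudo-effective (\cite{bdpp}). We will use the existence of good minimal models in the following form. It combines \cite[Theorem 1.1]{mm} with the log abundance theorem; both statements are recorded in \cite[Section 2]{ga}.
\end{say}

\begin{thm}\label{thm:mmp}
Let $(X,\Delta)$ be a projective $\Q$-factorial klt pair, where $\Delta$ is an effective $\Q$-divisor and $K_X+\Delta$ is pseudo-effective. Then some $(K_X+\Delta)$-minimal model program ends with a $\Q$-factorial klt pair $(Y,\Delta_Y)$ such that $K_Y+\Delta_Y$ is semiample.
\end{thm}

Recall that such a program extracts no divisor and preserves the Iitaka dimension of the log canonical class. If $X$ is smooth and $\Delta=0$, then $Y$ is terminal.

\begin{say}[Rationally connected varieties]\label{say:mrc}
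Given $L=\C(Y)$, we denote by $R(L)\subseteq L$ the function field of the base of the maximal rationally connected fibration of a smooth projective model of $Y$. It is algebraically closed in $L$, and the geometric generic fiber is rationally connected. The base is not uniruled by \cite{ghs}. It follows that any $\C$-embedding $L\to L'$ of function fields maps $R(L)$ into $R(L')$.

A smooth projective rationally connected variety over an algebraically closed field of characteristic zero has no nontrivial connected finite \'etale cover (\cite[Corollary 4.18]{debarre}). We also need the following theorem of Prokhorov--Shramov and Birkar.
\end{say}

\begin{thm}[\cite{ps,birkar}]\label{thm:jordan}
For each $n$ there is an integer $J(n)$ with the following property. Let $W$ be a rationally connected variety of dimension at most $n$ over an algebraically closed field of characteristic zero. Then every finite group of birational automorphisms of $W$ has an abelian subgroup of index at most $J(n)$.
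\end{thm}

\begin{say}[Semiabelian varieties]\label{say:semiabelian}
A morphism between semiabelian varieties is a homomorphism followed by a translation. A closed subvariety of a semiabelian variety with finite stabilizer is of log general type (see \cite{abramovich}). A variety of log general type has finitely many dominant endomorphisms (\cite{tsushima}).
\end{say}

\section{Periodic covers}\label{sec:covers}

Let $(X,f)$ be a system. If $L/K$ is finite and $\tau$ is an extension of $\sigma^k$, then $K\tau(L)$ is a quotient of $K\otimes_{\sigma^k,K}L$. Hence
\begin{equation}\label{eq:degree}
[K\tau(L):K]\le[L:K].
\end{equation}

\begin{defn}
A finite extension $L\subset\bar K$ of $K$ is \emph{periodic} if $L=K\tau(L)$ for some $k\ge1$ and some extension $\tau$ of $\sigma^k$. It is \emph{fixed} if it is Galois over $K$ and this holds with $k=1$. We write $K^\per$ for the union of the periodic extensions.
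\end{defn}

The equality $L=K\tau(L)$ says that $\tau$ induces an isomorphism $K\otimes_{\sigma^k,K}L\cong L$. So this definition agrees with the one in the introduction.

\begin{lemma}\label{lemma:basic}
The following holds.
\begin{enumerate}
\item Any finitely many periodic extensions lie in a common fixed extension.
\item Let $M$ be fixed, and let $\tau$ be an extension of $\sigma$. Then $E\mapsto K\tau(E)$ permutes the fields between $K$ and $M$ and preserves their degrees. All these fields are periodic.
\item If $L=K\tau(L)$ for an extension $\tau$ of $\sigma^k$, then the system $(L,\tau)$ satisfies $L^\per=K^\per$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $M/K$ is Galois and $\tau$ extends $\sigma^k$, then $M^{(k)}:=K\tau(M)$ is Galois over $K$ and does not depend on $\tau$. This operation commutes with composita, and $(M^{(k)})^{(l)}=M^{(k+l)}$.

Suppose that $L=K\tau(L)$, and let $M$ be the Galois closure of $L$. The field $M^{(k)}$ is Galois and contains $L$, so it contains $M$. By \eqref{eq:degree}, $M^{(k)}=M$. Therefore $MM^{(1)}\cdots M^{(k-1)}$ is fixed. A compositum of fixed extensions is fixed, and (1) follows.

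In (2), the isomorphism $K\otimes_{\sigma,K}M\cong M$ carries $K\otimes_{\sigma,K}E$ onto $K\tau(E)$. So $E\mapsto K\tau(E)$ is injective and preserves degrees. There are finitely many intermediate fields, so that some power $E\mapsto K\tau^k(E)$ of this map is the identity.

We now prove (3). A fixed extension $M$ of $K$ that contains $L$ satisfies $M=K\tau(M)=L\tau(M)$. Hence $K^\per\subseteq L^\per$ by (1). Conversely, suppose that $M=L\tau'(M)$, where $M/L$ is finite and $\tau'$ agrees with $\tau^j$ on $L$. Then $L=K\tau^j(L)\subseteq K\tau'(M)$, and so $M=K\tau'(M)$.
\end{proof}

Thus $K^\per$ is a Galois extension of $K$, and every extension of a power of $\sigma$ maps it into itself. We set
$$\Pi(f):=\Gal(K^\per/K).$$

\begin{rem}\label{rem:replace}
By Lemma \ref{lemma:basic}, every open subgroup of $\Pi(f)$ is equal to $\Pi(g)$, where $g$ is a lift of an iterate of $f$ to a periodic cover. If $f$ is transitive then so is $g$, by Lemma \ref{lemma:transitive}. If $g$ is exceptional then so is $f$.
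\end{rem}

The next result bounds the ramification of all periodic covers at once. Its proof adapts Jouanolou's argument with logarithmic forms, which Cantat applied to totally invariant hypersurfaces in \cite{cantat}.

\begin{prop}\label{prop:branch}
Let $(X,f)$ be a transitive system with $X$ smooth and projective. There is a reduced divisor $D\subset X$ such that every periodic cover is \'etale over $X\setminus D$. In particular, $\Pi(f)$ is topologically finitely generated.
\end{prop}

\begin{proof}
The map $f$ is defined away from a subset of codimension at least two, so that divisors can be pulled back. Let $R$ be the sum of the finitely many prime divisors at whose generic point $f$ is not \'etale. For any other prime divisor $P$, the closure $f(P)$ of the image of its generic point is a prime divisor. Consider the graph whose vertices are the prime divisors on $X$, with an edge between $P$ and $f(P)$ for each $P\not\subseteq R$.

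\medskip

\noindent\textit{Step 1. Branch divisors lie in finite connected components.}
Let $Y\to X$ be the cover given by a fixed extension. It is birational over $X$ to its pull-back by $f$. Hence it has the same ramification index over $P$ and over $f(P)$ whenever $P\not\subseteq R$. Its set of branch divisors is therefore a union of connected components of the graph, and these components are finite.

\medskip

\noindent\textit{Step 2. There are finitely many finite connected components.}
For a finite connected component $c$, set $D_c:=\sum_{P\in c}P$. Let $P\not\subseteq R$ be a prime divisor. Its multiplicity in $f^*D_c$ is the multiplicity of $f(P)$ in $D_c$, and $f(P)\in c$ if and only if $P\in c$. So $f^*D_c-D_c$ is supported on $R$.

Let $\mathscr{V}$ be the space of rational $1$-forms $\omega$ that can be written locally as
$$\omega=\sum_c a_c\,\frac{ds_c}{s_c}+(\text{a regular form}).$$
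Here the $a_c$ are complex numbers, almost all zero, and $s_c$ is a local equation of $D_c$. Set $\Res\,\omega:=\sum a_cD_c$. Any combination of the $D_c$ with trivial class in $H^1(X,\Omega^1_X)$ is the residue of such a form. If there were infinitely many finite components, $\mathscr{V}$ would thus have infinite dimension.

For $\omega\in\mathscr{V}$, the form $f^*\omega-\omega$ has logarithmic poles in codimension one, with residue $f^*\Res\,\omega-\Res\,\omega$. This divisor is supported on $R$. We obtain a linear map
$$f^*-\textup{id}\colon\mathscr{V}\longrightarrow H^0\big(X,\Omega^1_X(R)\big)$$
whose target has finite dimension. Its kernel consists of invariant forms. Choose invariant rational $1$-forms $\omega_1,\dots,\omega_r$ that are linearly independent over $K$, with $r$ maximal. Any invariant form can be written uniquely as $\sum u_i\omega_i$ with $u_i\in K$. Applying $f^*$ gives $\sigma(u_i)=u_i$, so that $u_i\in\C$. Hence the kernel has dimension at most $\dim X$, and $\mathscr{V}$ has finite dimension.

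\medskip

Set $D:=\sum_cD_c$. By Step 1, Lemma \ref{lemma:basic} (1) and purity of the branch locus, all periodic covers are \'etale over $X\setminus D$. So $\Pi(f)$ is a quotient of the profinite completion of $\pi_1(X\setminus D)$.
\end{proof}

\begin{exmp}\label{exmp:heisenberg}
Let $E$ be an elliptic curve, and let a hyperbolic matrix in $\textup{SL}_2(\Z)$ act on $A:=E\times E$ by an automorphism $a$. Then $a$ has no periodic curve. The matrix preserves a nonzero integral quadratic form, which provides a line bundle $\sL\not\equiv0$ with $a^*\sL\cong\sL$. Lift $a$ to an automorphism $f$ of the associated $\mathbb{G}_m$-torsor $X$.

The field of $f$-invariant functions is stable under $\mathbb{G}_m$, and its $\mathbb{G}_m$-invariant elements are constant. If it were larger than $\C$, it would contain a homogeneous function of nonzero weight. This would be a rational section of a nonzero power of $\sL$ with $a$-invariant divisor, which is impossible. So $(X,f)$ is transitive.

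There are finitely many \'etale covers of $X$ of each degree, and $f$ permutes them. They are therefore all periodic. The group $\pi_1(X)$ is a torsion-free nonabelian central extension of $\Z^4$ by $\Z$. Hence $\Pi(f)$ has no open abelian subgroup. Torsors of this kind show in the same way that special quasi-projective varieties need not have virtually abelian fundamental group (\cite{cdy}).
\end{exmp}

\section{Varieties that are not uniruled}\label{sec:nonuniruled}

In this section we construct a birational model with trivial canonical class on which no periodic cover ramifies in codimension one.

\begin{prop}\label{prop:model}
Let $(X,f)$ be a transitive system, and suppose that $X$ is not uniruled. Then $X$ is birational to a projective klt variety $Y$ with $K_Y\sim_\Q0$ such that every periodic cover is \'etale over $Y_\reg$.
\end{prop}

\begin{proof}
\noindent\textit{Step 1. A terminal model.}
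By \ref{say:kodaira} and Theorem \ref{thm:mmp}, we may assume that $X$ is projective, $\Q$-factorial and terminal, with $K_X\sim_\Q0$. Let $B$ be the sum of the prime divisors on $X$ over which some periodic cover ramifies. This sum is finite, by Proposition \ref{prop:branch} applied to a resolution of $X$. By Lemma \ref{lemma:basic} (1), there is a fixed extension $L$ that ramifies over every component of $B$.

\medskip

\noindent\textit{Step 2. We have $\kappa(X,B)=0$.}
Let $W$ be a smooth projective model of $L$ with a morphism $p\colon W\to X$, and write $K_W=p^*K_X+\Theta$ using compatible canonical divisors. Let $E\subset W$ be a prime divisor. The valuation $\textup{ord}_E$ restricts on $K$ to $e\cdot\textup{ord}_{E_0}$, where $e\ge1$ and $E_0$ is a prime divisor over $X$. The ramification formula gives
$$1+\textup{mult}_E\,\Theta=e\,\big(1+a(E_0,X)\big)$$
(see the proof of \cite[Proposition 5.20]{km}). Since $X$ is terminal, $\Theta$ is effective.

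Suppose that $E\subseteq p^{-1}(B)$. If $E_0$ is exceptional over $X$, then $a(E_0,X)>0$. Otherwise $E_0$ is a component of $B$, and $e\ge2$ because $L/K$ is Galois. In both cases $\textup{mult}_E\,\Theta>0$. It follows that $p^*B\le c\,\Theta$ for some $c>0$. As $\Theta\sim_\Q K_W$, we get
$$0\le\kappa(X,B)=\kappa(W,p^*B)\le\kappa(W).$$
Now $f$ lifts to $W$, and the lift is transitive by Lemma \ref{lemma:transitive}. Thus $\kappa(W)\le0$ by \ref{say:kodaira}.

\medskip

\noindent\textit{Step 3. End of proof.}
Choose a rational number $\varepsilon>0$ such that $(X,\varepsilon B)$ is klt, and let $(Y,\varepsilon B_Y)$ be given by Theorem \ref{thm:mmp}. Then $Y$ is klt and $K_Y\sim_\Q0$. The effective divisor $B_Y$ is semiample of Iitaka dimension zero, and hence $B_Y=0$. Since $X\map Y$ extracts no divisor, each prime divisor on $Y$ is the strict transform of a prime divisor on $X$ that is not contained in $B$. So no periodic cover ramifies over it. We conclude by purity of the branch locus.
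\end{proof}

\begin{cor}\label{cor:nonuniruled}
In the setup of Proposition \ref{prop:model}, the group $\Pi(f)$ has an open abelian subgroup.
\end{cor}

\begin{proof}
It is a quotient of the profinite completion of $\pi_1(Y_\reg)$. Apply Theorem \ref{thm:fgsw}.
\end{proof}

\section{Semiabelian factors}\label{sec:semiabelian}

\begin{lemma}\label{lemma:dominant}
Let $(X,f)$ be a transitive system. Suppose that there are a semiabelian variety $G$, a morphism $a\colon G\to G$ and a non-constant rational map $\alpha\colon X\map G$ with $\alpha\circ f=a\circ\alpha$. Then $(X,f)$ is exceptional.
\end{lemma}

\begin{proof}
Let $V$ be the closure of the image of $\alpha$, so that $a(V)$ is dense in $V$. The smallest translate of a semiabelian subvariety that contains $V$ is mapped onto itself by $a$. We may assume that it equals $G$. Then $a$ is an isogeny $a_0$ followed by a translation, and $a(V)=V$.

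Let $S$ be the identity component of the stabilizer of $V$. Then $a_0(S)\subseteq S$, so that $a$ induces a dominant endomorphism of $V/S\subseteq G/S$. By \ref{say:semiabelian}, this endomorphism has finite order. Lemma \ref{lemma:transitive} now shows that $V/S$ is a point. Hence $V=G$.
\end{proof}

\begin{prop}\label{prop:abelian}
Let $(X,f)$ be a transitive system. If $\Pi(f)$ has an infinite abelian quotient, then $(X,f)$ is exceptional.
\end{prop}

\begin{proof}
Take $X$ smooth and projective. If $h^1(X,\sO_X)>0$, apply Lemma \ref{lemma:dominant} to the Albanese map. So we may assume that $\Pic(X)$ is finitely generated. Set $U:=X\setminus D$, where $D$ is given by Proposition \ref{prop:branch}, and
$$M:=K^*/\C^*,\qquad\Lambda:=\sO(U)^*/\C^*.$$
The group $\Lambda$ is free of finite rank. It is the kernel of the map $\textup{div}_U\colon M\to\Div(U)$, whose cokernel is $\Pic(U)$.

Let $T\subseteq M\otimes\Q/\Z$ be the group of classes $u\otimes\frac1m$ such that $u$ has an $m$-th root in $K^\per$. By Kummer theory, $T$ is the Pontryagin dual of the abelianization of $\Pi(f)$. It has the following properties.
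\begin{enumerate}
\item[(a)] It is infinite, by assumption.
\item[(b)] We have $\sigma(T)\subseteq T$, since an extension of $\sigma$ maps $K^\per$ into itself.
\item[(c)] It maps to zero in $\Div(U)\otimes\Q/\Z$, since $K^\per$ is unramified over $U$.
\end{enumerate}
The kernel of $M\otimes\Q/\Z\to\Div(U)\otimes\Q/\Z$ is an extension of the finite group $\Pic(U)_{\textup{tors}}$ by $\Lambda\otimes\Q/\Z$. By (a) and (c), the group $T_0:=T\cap(\Lambda\otimes\Q/\Z)$ is infinite.

For $j\ge0$, consider the homomorphism
$$\delta_j\colon\Lambda\to\Div(U)^{j+1},\qquad u\mapsto\big(\textup{div}_U(\sigma^iu)\big)_{0\le i\le j}.$$
The kernels form a decreasing sequence of saturated subgroups of $\Lambda$. So they are all equal to a subgroup $\Lambda_\infty$ for $j$ large, and $\sigma(\Lambda_\infty)\subseteq\Lambda_\infty$. Suppose that $\Lambda_\infty=0$. Then $\delta_j$ embeds $\Lambda$ in a free abelian group for $j$ large, and hence $\delta_j\otimes\Q/\Z$ has finite kernel. But this kernel contains $T_0$ by (b) and (c), which is absurd.

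Let $u_1,\dots,u_r\in K^*$ represent a basis of $\Lambda_\infty\neq0$. We have $\sigma(u_i)=c_i\prod_ju_j^{a_{ij}}$ with $c_i\in\C^*$ and $a_{ij}\in\Z$. Lemma \ref{lemma:dominant} then applies to the map $(u_1,\dots,u_r)\colon X\map\mathbb{G}_m^r$.
\end{proof}

\begin{lemma}\label{lemma:converse}
If $(X,f)$ is exceptional, then $\Pi(f)$ is infinite.
\end{lemma}

\begin{proof}
Let $Y$, $g$, $G$, $a$ and $\alpha$ be as in the definition, with $g$ a lift of $f^k$. Set $L:=\C(Y)$, and let $\tau$ be an extension of $\sigma^k$ that restricts to $g^*$ on $L$. The field $L$ lies in a fixed extension $M$, and $\tau$ induces an isomorphism $K\otimes_{\sigma^k,K}M\cong M$. So $K\tau(L)\subseteq L$ has the same degree as $L$, and $L=K\tau(L)$. By Lemma \ref{lemma:basic} (3), it suffices to show that $\Pi(g)$ is infinite.

The map $a$ is dominant, so it is an isogeny followed by a translation. Let $m$ be prime to its degree. The pull-back by $a$ of the cover $[m]\colon G\to G$ is isomorphic to that cover. Set $E:=\alpha^*\C(G)$, and let $E_m/E$ be the Galois extension given by $[m]$. Then $E_m=E\tau(E_m)$, and hence $LE_m=L\tau(LE_m)$. Thus $LE_m$ is periodic over $L$. If $E'$ denotes the algebraic closure of $E$ in $L$, then
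$$[LE_m:L]\ge[E_m:E]/[E':E].$$
This tends to infinity with $m$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Finite generation follows from Proposition \ref{prop:branch}, and (2) is Corollary \ref{cor:nonuniruled}. The ``if'' part of (3) is Lemma \ref{lemma:converse}. For the remaining assertions, Remark \ref{rem:replace} allows us to replace $\Pi:=\Pi(f)$ by any open subgroup. Set $n:=\dim X$.

\medskip

\noindent\textit{Step 1. Choice of a fibration.}
Replace $K$ by a periodic extension $L$ for which $R(L)$ has the largest possible transcendence degree. Set $F:=R(K)$, and let $\bar F\subseteq\bar K$ be its algebraic closure. By \ref{say:mrc}, we have $\sigma(F)\subseteq F$. So $(F,\sigma)$ is a transitive system on a variety that is not uniruled, possibly a point.

Let $L$ be any periodic extension of $K$. The field $R(L)$ contains $F$, has the same transcendence degree, and is algebraically closed in $L$. Hence
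$$R(L)=L\cap\bar F.$$
Since $F$ is algebraically closed in $K$, the fields $K$ and $\bar F$ are linearly disjoint over $F$. Therefore $F_1\mapsto KF_1$ is a bijection from subextensions of $\bar F/F$ to subextensions of $K\bar F/K$, and it preserves degrees. Set
$$F':=K^\per\cap\bar F\qquad\text{and}\qquad N:=\Gal(K^\per/KF').$$
Then $K^\per\cap K\bar F=KF'$, and there is an exact sequence
$$1\longrightarrow N\longrightarrow\Pi\longrightarrow\Gal(F'/F)\longrightarrow1.$$
Replacing $\Pi$ by an open subgroup $\Pi'$ leaves $\bar F$ and $F'$ unchanged, and replaces $N$ by $N\cap\Pi'$.

\medskip

\noindent\textit{Step 2. The group $\Gal(F'/F)$ has an open abelian subgroup.}
Let $L$ be a fixed extension, and let $\tau$ be an extension of $\sigma$. We have $\tau\big(R(L)\big)\subseteq R(L)$ by \ref{say:mrc}. By Lemma \ref{lemma:basic} (2), the fields $K\tau\big(R(L)\big)\subseteq KR(L)$ have the same degree over $K$, so they are equal. Linear disjointness then gives
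$$F\tau\big(R(L)\big)=R(L).$$
In other words, $R(L)$ is a periodic extension for the system $(F,\sigma)$. As $F'$ is the union of the fields $R(L)$, we get $F'\subseteq F^\per$. The claim follows from Corollary \ref{cor:nonuniruled}.

\medskip

\noindent\textit{Step 3. The group $N$ has an open abelian subgroup.}
Let $L$ be a fixed extension, and let $N_L$ be the image of $N$ in $\Gal(L/K)$. The group $N_L$ fixes $R(L)$ pointwise. So it acts faithfully by $\bar F$-automorphisms on the field $L\otimes_{R(L)}\bar F$. By \ref{say:mrc}, this is the function field of a rationally connected variety over $\bar F$ of dimension at most $n$.

By Theorem \ref{thm:jordan}, the finite set of abelian subgroups of $N_L$ of index at most $J(n)$ is not empty. These sets form an inverse system as $L$ varies, the transition maps being given by taking images. A point of the inverse limit yields a closed abelian subgroup of $N$ of index at most $J(n)$.

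\medskip

By Steps 2 and 3, we may assume from now on that both $N$ and $\Pi/N$ are abelian.

\medskip

\noindent\textit{Step 4. An open subgroup of $\Pi$ centralizes $N$.}
Choose a smooth projective model $X$ with a morphism to a projective model of $F$. Let $W$ be its geometric generic fiber. Then $W$ is smooth, projective and rationally connected over $\bar F$, with function field $K\bar F$. Set $\Gamma:=\Gal(K^\per\bar F/K)$. The restriction map $\Gamma\to\Pi$ is surjective, and it identifies the normal subgroup $\Gal(K^\per\bar F/K\bar F)$ with $N$.

By Proposition \ref{prop:branch}, the extension $K^\per\bar F/K\bar F$ ramifies over only finitely many prime divisors $P_1,\dots,P_s$ on $W$. Choose a valuation $w_i$ of $K^\per\bar F$ above each $P_i$, and let $I_i\subseteq N$ be its inertia group. Since $W$ is simply connected, purity shows that the $I_i$ generate $N$ topologically.

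The group $\Gamma$ permutes the $P_i$. Let $\Gamma_0$ be the open subgroup that fixes each of them. Pick $\gamma\in\Gamma_0$ and an index $i$. As $N$ acts transitively on the valuations above $P_i$, we can write $\gamma=\nu\delta$, where $\nu\in N$ and $\delta$ fixes $w_i$. The ramification is tame, so $\delta$ acts on $I_i$ through its action on roots of unity. This action is trivial because $\C\subseteq K$. The element $\nu$ also centralizes $I_i$, since $N$ is abelian. Hence $\Gamma_0$ centralizes $N$.

The image $\Pi_0$ of $\Gamma_0$ in $\Pi$ is open. Its commutator subgroup lies in $N$, and is therefore central in $\Pi_0$. This proves (1).

\medskip

\noindent\textit{Step 5. End of proof.}
Suppose that $\Pi$ is infinite. If $\Pi/N$ is finite, replace $\Pi$ by its open subgroup $N$. In either case $\Pi$ now has an infinite abelian quotient, and the system is exceptional by Proposition \ref{prop:abelian}. This proves (3). \qed

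\section{Proof of Theorem \ref{thm:correspondences}}\label{sec:correspondences}

In this section, $(X,f)$ is transitive and not exceptional. By Theorem \ref{thm:main}, the field $K^\per$ is finite over $K$. It is the function field of $\wt X$. We fix an extension $\tau_0$ of $\sigma$, and define $\wt f$ by letting $\wt f^*$ be the restriction of $\tau_0$ to $K^\per$.

\begin{lemma}\label{lemma:lifts}
Let $\tau$ be an extension of $\sigma^m$. Then $\tau^j$ and $\tau_0^{mj}$ agree on $K^\per$ for some $j\ge1$.
\end{lemma}

\begin{proof}
The formula $\varphi(\gamma):=\tau_0^{-1}\gamma\tau_0$ defines an endomorphism of $\Gal(\bar K/K)$. Since $K^\per=K\tau_0(K^\per)$, the element $\varphi(\gamma)$ is trivial on $K^\per$ if and only if $\gamma$ is. So $\varphi$ induces an automorphism of the finite group $\Pi(f)$. Write $\tau=\tau_0^m\gamma$. Then
$$\tau^j=\tau_0^{mj}\,\varphi^{m(j-1)}(\gamma)\cdots\varphi^m(\gamma)\,\gamma.$$
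The last $j$ factors have trivial product in $\Pi(f)$ when $j$ is the order of the finite group $\Pi(f)\rtimes\langle\varphi\rangle$.
\end{proof}

The descending chain used below is standard in difference algebra (see \cite{babbitt}).

\begin{prop}\label{prop:sandwich}
Let $(V,g)$ be a system, and let $p\colon V\map X$ be a dominant, generically finite map with $p\circ g=f^m\circ p$ for some $m\ge1$. Then there exist integers $k\ge0$ and $j\ge1$, and a dominant rational map $u\colon\wt X\map V$, such that
$$p\circ u=f^k\circ\pi\qquad\text{and}\qquad u\circ\wt f^{\,mj}=g^j\circ u.$$
If $f$ is birational, one can take $k=0$.
\end{prop}

\begin{proof}
Embed $L:=\C(V)$ in $\bar K$ over $K$, and extend $g^*$ to an extension $\tau$ of $\sigma^m$. The fields $L_i:=K\tau^i(L)$ are finite over $K$. They satisfy
$$L_{i+1}=K\tau(L_i)\subseteq L_i.$$
So $L_{i+1}=L_i$ for some $i\ge0$, and this field is periodic. If $f$ is birational, then $\tau(K)=K$ and $[\tau(L):K]=[L:K]$, so that we can take $i=0$.

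We have shown that $\tau^i(L)\subseteq K^\per$. Let $u$ be the rational map such that $u^*$ is the restriction of $\tau^i$ to $L$. On $K$, the map $\tau^i$ equals $\sigma^{mi}$, which gives the first identity with $k=mi$. The second one follows from $\tau^j\tau^i=\tau^i\tau^j$, where $j$ is given by Lemma \ref{lemma:lifts}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:correspondences}]
Suppose that $V$ is invariant under $(f\times f')^m$, and let $g$ be the induced self-map of $V$. It is dominant, since $V$ is dominant and generically finite over $X$. Apply Proposition \ref{prop:sandwich} to the first projection. Then take $\ell:=mj$, and let $h$ be the composition of $u$ with the second projection.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:commensurable}]
If $\wt f^{\,\ell}$ and $\wt{f'}{}^{\ell}$ are conjugate, the image in $X\times X'$ of the graph of a conjugacy has the required properties.

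Conversely, let $V$ be a subvariety as in the statement, invariant under $(f\times f')^m$. Let $\tau$ be an automorphism of an algebraic closure of $\C(V)$ that extends the induced map. Since $f$ and $f'$ are birational, the proof of Proposition \ref{prop:sandwich} gives $\tau\big(\C(V)\big)=\C(V)$. By Lemma \ref{lemma:basic} (3), the three systems $X$, $V$ and $X'$ have the same field of periodic covers. This identifies $\wt X$ and $\wt{X'}$ birationally. By Lemma \ref{lemma:lifts}, a sufficiently divisible power $\tau^j$ induces both $\wt f^{\,mj}$ and $\wt{f'}{}^{mj}$.
\end{proof}

\begin{rem}\label{rem:trichotomy}
Let $V\subseteq X^r$ be a subvariety that dominates each factor and is invariant under an iterate of $f\times\cdots\times f$. Call $V$ \emph{binary} if there is a set $I$ of indices such that $V$ dominates $X^I$, and such that each coordinate $x_j$ is algebraic on $V$ over a single coordinate $x_{i(j)}$ with $i(j)\in I$. The trichotomy of \cite{ch99,ch08} shows that this is automatic for systems of rank one, in the sense of those papers, that are unrelated to algebraic groups. This is the reduction used in \cite{ms}.

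Counting dimensions shows that a binary $V$ is the product of its projections to the blocks $\{j\,:\,i(j)=i\}$. Proposition \ref{prop:sandwich} applies to each of them. Hence $V$ is the closure of the image of a map
$$\wt X^I\map X^r,\qquad(y_i)_{i\in I}\mapsto\big(h_j(y_{i(j)})\big)_{1\le j\le r},$$
where $h_j\circ\wt f^{\,\ell}=f^\ell\circ h_j$ for all $j$ and some $\ell\ge1$.
\end{rem}

We close with two further classes of multivalued objects that are controlled by $\wt X$.

\begin{cor}\label{cor:difference}
Let $(X,f)$ be a transitive system that is not exceptional.
\begin{enumerate}
\item Let $\tau$ be an extension of $\sigma$. Suppose that $y\in\bar K$ satisfies
$$a_0\,y+a_1\,\tau(y)+\cdots+a_r\,\tau^r(y)=b,$$
where $a_i,b\in K$ and $a_0a_r\neq0$. Then $y$ is a rational function on $\wt X$.
\item Let $V$ be a subvariety of a Grassmann bundle of $T_{X_\reg}$ that is dominant and generically finite over $X$. If $V$ is invariant under the differential of an iterate of $f$, then $\pi$ factors through $V$. In particular, every invariant web splits into foliations on $\wt X$.
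\end{enumerate}
\end{cor}

\begin{proof}
In (1), set $L:=K\big(y,\tau(y),\dots,\tau^{r-1}(y)\big)$. Since $a_r\neq0$, we have $K\tau(L)\subseteq L$. Since $a_0\neq0$, we have $y\in K\tau(L)$. So $L=K\tau(L)$, and $L\subseteq K^\per$.

In (2), the differential of $f^m$ is invertible at a general point. It therefore maps $V$ generically injectively into the pull-back of $V$ by $f^m$. Both have the same degree over $X$, so $V$ is a periodic cover.
\end{proof}

\end{document}
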